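\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{choice}[theorem]{Choice of constants}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\hh}{\mathbb H}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\CAT}[1]{\mathrm{CAT}(#1)}
\newcommand{\hor}{\mathcal H}
\newcommand{\ver}{\mathcal V}
\newcommand{\Ybar}{\overline Y}

\begin{document}

\title[Exotic Kazhdan groups with sphere boundary]{Exotic hyperbolic Kazhdan groups\\ with sphere boundary}
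\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\geq 2$ we construct cocompact lattices in $\Sp(m,1)$ with an infinite normal subgroup such that the quotient is word hyperbolic and its boundary is still the sphere $S^{4m-1}$. The quotients have property (T) and act geometrically on $\CAT{-1}$ spaces homeomorphic to $\rr^{4m}$, but all their linear representations have finite image. We deduce that a lattice in $\Sp(m,1)$ can act minimally on $S^{4m-1}$ with infinite kernel, so that there is no global rigidity for continuous actions on this sphere.
\end{abstract}

\maketitle

\section{Introduction}

Groups with Kazhdan's property (T) are plentiful, but it is hard to find any that resemble fundamental groups of closed aspherical manifolds, apart from lattices in Lie groups. Caprace \cite{Cap18} records two problems of M.~Kapovich to this effect. The first is to find a closed nonpositively curved manifold with Kazhdan fundamental group that is not homeomorphic to a locally symmetric space. The second is to find a Kazhdan Poincar\'e duality group that is not a lattice in a connected Lie group. For word hyperbolic groups the problem has a version at infinity, in the spirit of the Cannon Conjecture.

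\begin{question}\label{q:sphere}
Let $G$ be a word hyperbolic group with property (T) whose Gromov boundary is a sphere. Must $G$ act geometrically on a symmetric space?
\end{question}

Here an action is \emph{geometric} if it is proper, cocompact and isometric. The classical examples are the cocompact lattices in $\Sp(m,1)$ for $m\geq 2$, with boundary $S^{4m-1}$, and those in $F_4^{-20}$, with boundary $S^{15}$. Up to finite groups, we know of no others in the literature.

These lattices are superrigid \cite{Cor92,GS92}, and the Zimmer program asks how much of this rigidity survives for actions on compact manifolds \cite{Fis11}. For a torsion-free cocompact lattice, the action on the sphere at infinity is locally rigid even among continuous actions: every $C^0$-small perturbation is semiconjugate to it, by a theorem of Bowden--Mann \cite{BM22}. The global question is the following.

\begin{question}\label{q:action}
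Let $\Lambda$ be a cocompact lattice in $\Sp(m,1)$, with $m\geq 2$. Is every minimal action of $\Lambda$ on $S^{4m-1}$ by homeomorphisms semiconjugate to the standard one? Does it at least have finite kernel?
\end{question}

We have not seen these two questions in print in exactly this form. We show that both have a negative answer, for every $m\geq 2$. Being hyperbolic, $\Lambda$ has many infinite quotients, and they all inherit property (T). The difficulty is to keep the sphere. Coning off a closed geodesic, for instance, creates a point with link $S^1\times S^{4m-2}$ and destroys Poincar\'e duality. We kill copies of the binary icosahedral group instead. This creates singularities whose transverse link is the Poincar\'e homology sphere, and by the double suspension theorem such singularities are topologically invisible.

\begin{theorem}\label{thm:main}
Let $m\geq 2$. There is a sequence of torsion-free cocompact lattices $\Lambda_q<\Sp(m,1)$ and of epimorphisms $\Lambda_q\to Q_q$ with infinite kernel, such that the following hold.
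\begin{enumerate}
\item\label{item:cat} $Q_q$ acts geometrically on a $\CAT{-1}$ space homeomorphic to $\rr^{4m}$.
\item\label{item:sphere} $Q_q$ is word hyperbolic, has property (T), and has Gromov boundary homeomorphic to $S^{4m-1}$.
\item\label{item:euler} The rational Euler characteristic of $Q_q$ tends to infinity with $q$. In particular, infinitely many isomorphism types occur.
\end{enumerate}
\end{theorem}

Since the kernels are infinite, these groups are far from being lattices.

\begin{corollary}\label{cor:main}
The groups in Theorem~\ref{thm:main} have the following properties.
\begin{enumerate}
\item\label{item:linear} Every finite-dimensional linear representation of $Q_q$, over any field, has finite image.
\item\label{item:qi} $Q_q$ is not quasi-isometric to a symmetric space, and no finite-index subgroup of $Q_q$ is a lattice in a connected Lie group.
\item\label{item:action} $\Lambda_q$ acts minimally on $S^{4m-1}$ by homeomorphisms, with infinite kernel. There is no continuous equivariant map, in either direction, between this action and the standard one.
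\end{enumerate}
\end{corollary}

\begin{remark}[Torsion]\label{rmk:torsion}
We do not claim that $Q_q$ is virtually torsion-free. Thus we obtain closed negatively curved topological orbifolds rather than manifolds, and we do not solve Kapovich's two problems as they are stated. Our metrics are Riemannian only outside a subset of codimension four.
\end{remark}

\begin{remark}[Kazhdan subgroups]
Lafont--Ruffoni \cite{LR25} construct closed negatively curved manifolds of each dimension at least $9$ whose fundamental groups contain an infinite subgroup with property (T). Manning--Ruffoni \cite{MR26} find such subgroups in hyperbolic groups with Pontryagin sphere boundary. In both cases the ambient group splits, so it does not have property (T).
\end{remark}

\begin{remark}[Changing cone angles]
Our construction can be viewed as a quaternionic counterpart of those of Gromov--Thurston \cite{GT87} and Mostow--Siu \cite{MS80}, which change the cone angle along a totally geodesic submanifold of codimension two. Quaternionic hyperbolic space has no such submanifold when $m\geq 2$, and we work in codimension four. The principle that dividing by rotations through large angles preserves an upper curvature bound goes back to Gromov \cite{Gro01}; see \cite{FM10} for cone-offs by warped products. Our curvature estimate near the singular set uses Anderson's idea of making the normal directions very negatively curved \cite{And87}. The slow return to the symmetric metric is similar to Minemyer's interpolation in the complex hyperbolic case \cite{Min}. For the role of the binary icosahedral group in deciding when an orbit space is a manifold, see Lange \cite{Lan19}.
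\end{remark}

\begin{remark}[The boundary]
The sphere in part \eqref{item:sphere} of Theorem~\ref{thm:main} does not come for free from part \eqref{item:cat}. Davis--Januszkiewicz \cite{DJ91} used the double suspension theorem to build nonpositively curved manifolds that are homeomorphic to $\rr^n$ and whose boundary is not a sphere. We identify the boundary with the recognition theorems of Edwards and Quinn. Homology manifolds enter the study of boundaries in a similar way in \cite{Bes96,BLW10}.
\end{remark}

\subsection*{Outline of the paper}
The binary icosahedral group $H$ acts on quaternionic hyperbolic space with a quaternionic hyperplane $P$ as its fixed set. We take a lattice $\Gamma$ containing $H$ for which the translates of $P$ are far apart. In a wide tube around each translate we change the metric, so that the normal link becomes a round $3$-sphere of radius $20$. We can then divide by $H$ without losing negative curvature. Our group is the quotient of $\Gamma$ by the normal closure of $H$. To understand its boundary we push $2$-discs out to infinity along geodesics, which is possible because the set of points where this flow runs into a singularity has codimension three.

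In \S\ref{sec:prelim} we fix notation, construct the lattices, and state the results from manifold topology that we need. The new metric is built in \S\ref{sec:metric}. In \S\ref{sec:boundary} we construct the $\CAT{-1}$ space and study its boundary. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in \S\ref{sec:proofs}, and \S\ref{sec:questions} contains some questions.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper $m\geq 2$ is fixed and $n=4m$.

\subsection{Quaternionic hyperplanes}\label{sec:hyperplanes}
Let $\hh$ be the quaternions and let $\tau=(1+\sqrt5)/2$. On the right vector space $\hh^{m+1}$ consider the Hermitian form
\[
\langle x,y\rangle=-\tau\,\bar x_0y_0+\bar x_1y_1+\dots+\bar x_my_m .
\]
Its isometry group is $\Sp(m,1)$, and the set $X$ of negative lines is quaternionic hyperbolic space. We normalize its sectional curvature to lie in $[-4,-1]$. A vector $v$ with $\langle v,v\rangle=1$ determines a \emph{hyperplane}, consisting of the negative lines orthogonal to $v$. If two such vectors satisfy $|\langle v,v'\rangle|>1$, then the distance $d$ between their hyperplanes is given by $\cosh d=|\langle v,v'\rangle|$.

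Let $e$ be the last standard basis vector and let $P$ be its hyperplane. It is totally geodesic of dimension $n-4\geq 4$. Let $E\to P$ be its unit normal bundle. The matrices $\operatorname{diag}(1,\dots,1,u)$ with $|u|=1$ form a copy of $\Sp(1)$ which fixes $P$ pointwise and makes $E$ a principal bundle. The normal connection gives a splitting $TE=\hor\oplus\ver$ into horizontal and vertical parts. Let $g_\hor$ be the metric pulled back from $P$, and let $g_\ver$ be the unit round metric on the fibers. For positive functions $h$ and $f$ of $r$, put
\[
g_{h,f}=dr^2+h^2g_\hor+f^2g_\ver\qquad\text{on }(0,\infty)\times E=X\smallsetminus P .
\]
Each of these metrics is invariant under the stabilizer of $P$ in $\Sp(m,1)$, which acts transitively on $E$. The symmetric metric is given by $h=\cosh r$ and $f=\sinh r\cosh r$.

Let $H<\Sp(1)$ be the binary icosahedral group, of order $120$, in its standard position. The coordinates of its elements lie in $F=\qq(\sqrt5)$. Every nontrivial element has real part at most $\tau/2=\cos(\pi/5)$, so it moves every point of $S^3$ a distance at least $\pi/5$. The quotient $\Sigma=S^3/H$ is the Poincar\'e homology sphere, and $\rr^4/H$ is the open cone on $\Sigma$.

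\subsection{The lattices}\label{sec:lattices}
Let $\mathcal O\subset\hh$ be the $\zz[\tau]$-span of $H$. It is an order in the quaternion algebra spanned over $F$ by $1,i,j,k$. Let $\sigma$ be the nontrivial automorphism of $F$, applied to quaternions coordinatewise. Since $\tau^\sigma<0$, the $\sigma$-conjugate of our Hermitian form is positive definite. Hence the matrices in $\Sp(m,1)$ with entries in $\mathcal O$ form a cocompact lattice \cite{BHC62}, and this lattice contains $H$.

For an integer $q\geq 3$, let $\Lambda_q$ be the normal subgroup of matrices congruent to the identity modulo $q\mathcal O$. It has finite index, and it is torsion-free by Minkowski's lemma. Put $\Gamma_q=\Lambda_qH$. This group does not contain $-1$, so it acts faithfully on $X$.

\begin{lemma}\label{lem:lattice}
Let $g\in\Lambda_q$. Then either $ge=e$, or $\cosh d(P,gP)\geq q^2/2-1$. Consequently $\Gamma_q=\Lambda_q\rtimes H$, and the stabilizer of $P$ in $\Gamma_q$ is the direct product of $H$ and the stabilizer of $P$ in $\Lambda_q$.
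\end{lemma}

\begin{proof}
Let $z=\langle e,ge\rangle$, and write $z=1+q\beta$ with $\beta\in\mathcal O$. If $\beta=0$, then $ge-e$ is isotropic. It is therefore zero, because the conjugate form is definite.

If $\beta\neq0$, then $|\beta|^2$ is a nonzero algebraic integer of $F$, so $|\beta|\,|\beta^\sigma|\geq1$. The Cauchy--Schwarz inequality for the conjugate form gives $|z^\sigma|\leq1$, so $|\beta^\sigma|\leq 2/q$. Hence $|z|\geq q^2/2-1>1$, which gives the distance estimate.

In particular, an element of $\Lambda_q$ that preserves $P$ is block diagonal with last entry $1$. Such an element commutes with $H$, and lies in $H$ only if it is trivial.
\end{proof}

\subsection{Recognizing manifolds}\label{sec:recognition}
All coefficients are integers. An \emph{ANR homology $k$-manifold} is a finite-dimensional, locally compact, separable metric absolute neighborhood retract whose local homology groups are those of $\rr^k$. A metric space has the \emph{disjoint discs property} if any two maps of the $2$-disc into it can be approximated by maps with disjoint images. For cohomology manifolds we follow \cite[Chapter~I]{Bor60}; see also \cite[\S V.16]{Bre97}. We use the following known results.

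\begin{theorem}\label{thm:recognition}\leavevmode
\begin{enumerate}
\item\label{item:ds} \textup{(Cannon, Edwards \cite{Can79})} The space $\rr\times(\rr^4/H)$ is a topological manifold.
\item\label{item:hur} \textup{(Hurewicz, Newman \cite{Hur35,New50})} A finite-dimensional compact metric cohomology $k$-manifold in which small loops bound small discs is an ANR homology $k$-manifold.
\item\label{item:quinn} \textup{(Quinn \cite{Qui87})} A connected ANR homology manifold has an index in $1+8\zz$. The index is unchanged on passing to a nonempty connected open subset, is multiplicative under products, and equals $1$ for manifolds.
\item\label{item:edwards} \textup{(Edwards, Quinn \cite{Dav86,Qui87})} A connected ANR homology manifold of dimension at least $5$ that has index $1$ and the disjoint discs property is a topological manifold.
\end{enumerate}
\end{theorem}

Statement \eqref{item:hur} is a combination of standard facts. A cohomology manifold is cohomologically locally connected in all degrees, hence locally connected in the sense of \v Cech homology. The local Hurewicz theorem then makes it locally $j$-connected for all $j$, and a finite-dimensional compactum with this property is an ANR.

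\section{The metric near a hyperplane}\label{sec:metric}

In this section we construct a negatively curved metric on $X$ that has a large cone angle along $P$ and is symmetric far from $P$. We then show that its quotient by $H$ is negatively curved along $P$.

\subsection{The curvature of \texorpdfstring{$g_{h,f}$}{the warped metrics}}
Put
\[
a=h'/h,\qquad b=f'/f,\qquad c=f/h^2 .
\]
By rescaling $\hor$ and $\ver$, we identify the tangent spaces of $g_{h,f}$ isometrically with those of $g_{1,1}$. We regard a curvature tensor $R$ as a quadratic form on bivectors, so that $R(u\wedge v)$ is the sectional curvature when $u,v$ are orthonormal. We write $R_P$ for the curvature of $P$, evaluated on the $\bigwedge^2\hor$ component. The \emph{tangential} and \emph{radial} parts of a bivector are its components in $\bigwedge^2TE$ and $\partial_r\wedge TE$.

\begin{lemma}\label{lem:curvature}
There are bounded fields of quadratic forms $A_1,A_2,B_1,B_2$ over $E$, independent of $h$ and $f$, such that the curvature of $g_{h,f}$ is
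\begin{equation}\label{eq:curvature}
R=\Delta+h^{-2}R_P+c(b-a)A_1+c^2A_2+h^{-2}B_1+ch^{-1}B_2 .
\end{equation}
Here $\Delta$ is the diagonal form with the following eigenvalues:
\[
\begin{array}{ccccc}
\bigwedge^2\hor&\hor\wedge\ver&\bigwedge^2\ver&\partial_r\wedge\hor&\partial_r\wedge\ver\\[2pt]
-a^2&-ab&f^{-2}-b^2&-h''/h&-f''/f .
\end{array}
\]
The value $A_1(\omega)$ is bilinear in the tangential and radial parts of $\omega$, the value $A_2(\omega)$ depends only on the tangential part, and $B_1$ and $B_2$ vanish on $\bigwedge^2\hor$.
\end{lemma}

\begin{proof}
We first consider a level set $\{r\}\times E$. Let $e_i$ be the horizontal lifts of a local orthonormal frame of $P$, and let $v_1,v_2,v_3$ be the fundamental vector fields of the principal action corresponding to $i,j,k$. Then
\[
[e_i,e_j]=\sum_l\kappa_{ij}^le_l+\sum_\alpha\Omega_{ij}^\alpha v_\alpha,\qquad [e_i,v_\alpha]=0,
\]
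where the $\kappa_{ij}^l$ are functions on $P$, and the $v_\alpha$ satisfy the relations of $\mathfrak{sp}(1)$. In the orthonormal frame $e_i/h$, $v_\alpha/f$, the structure functions are $h^{-1}\kappa$, $c\,\Omega$ and $\pm2f^{-1}$.

By the Koszul formula, the intrinsic curvature is a sum of products of two structure functions and of derivatives of structure functions along the frame. The terms without $\Omega$ give the curvature of the product metric, namely $h^{-2}R_P$ together with $f^{-2}$ on $\bigwedge^2\ver$. The terms quadratic in $\Omega$ give $c^2A_2$. Each term linear in $\Omega$ carries a factor $cf^{-1}=h^{-2}$ or $ch^{-1}$, and these terms define $B_1$ and $B_2$. They vanish on $\bigwedge^2\hor$ by O'Neill's formula \cite[Theorem~9.28]{Bes87}.

The shape operator of the level set is $a+(b-a)\pi_\ver$, where $\pi_\ver$ is the projection to $\ver$. The Gauss equation and the radial curvature equation supply the remaining terms of $\Delta$. The covariant derivative of $\pi_\ver$ along the level set is linear in $c\,\Omega$, so the Codazzi equation contributes a term $c(b-a)A_1$ of the stated form. Finally, the four forms are invariant under a group acting transitively on $E$, so they are bounded.
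\end{proof}

\subsection{Opening the cone angle}\label{sec:opening}
Set $\lambda=20$.

\begin{lemma}\label{lem:near}
The following holds for all sufficiently large $\mu\geq\lambda$. Let $h=\cosh\mu r$, and let $f$ be a smooth function on $[0,\infty)$ with
\[
f(0)=0,\qquad 1\leq f'\leq\lambda\cosh\mu r,\qquad f''\geq\mu^2f .
\]
Then $g_{h,f}$ has sectional curvature at most $-1/2$.
\end{lemma}

\begin{proof}
The functions $(f')^2-\mu^2f^2$ and $f'\sinh\mu r-\mu f\cosh\mu r$ are nondecreasing. The first is thus at least $1$ and the second at least $0$. This gives $b^2-f^{-2}\geq\mu^2$ and $ab\geq\mu^2$. So the last four eigenvalues of $\Delta$ are at most $-\mu^2$. From $f\leq(\lambda/\mu)\sinh\mu r$ we get
\[
c\leq\lambda/\mu\leq1,\qquad 0\leq ca\leq\lambda,\qquad 0\leq cb=f'/h^2\leq\lambda .
\]

Let $\omega$ be a decomposable unit bivector. Let $\omega_0$ be its component in $\bigwedge^2\hor$, and put $x=|\omega-\omega_0|$. As $\omega_0$ is decomposable, we have $R_P(\omega_0)\leq-|\omega_0|^2$. Moreover $a^2+h^{-2}\geq1$. The forms $A_1,B_1,B_2$ vanish on $\omega_0$, so their values at $\omega$ are bounded by a constant times $x$. Hence \eqref{eq:curvature} gives a constant $C$, depending only on $m$, such that
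\begin{align*}
R(\omega)&\leq-(1-x^2)-\mu^2x^2+C(\lambda+2)x+C\lambda^2/\mu^2\\
&\leq-1+\frac{C^2(\lambda+2)^2}{4(\mu^2-1)}+\frac{C\lambda^2}{\mu^2}.
\end{align*}
This is at most $-1/2$ when $\mu$ is large.
\end{proof}

\begin{choice}\label{choice:mu}
Fix $\mu$ as in Lemma~\ref{lem:near}, and put
\[
h_0=\cosh\mu r,\qquad f_0=(\lambda/\mu)\sinh\mu r .
\]
Let $X_0$ be the completion of $X\smallsetminus P$ for the metric $g_{h_0,f_0}$.
\end{choice}

The completion adds back $P$ with its original metric, and the normal link along $P$ is a round sphere of radius $f_0'(0)=\lambda$. The bundle projection $X_0\to P$ is $1$-Lipschitz because $h_0\geq1$.

\begin{lemma}\label{lem:X0}
The space $X_0$ is $\CAT{-1/2}$.
\end{lemma}

\begin{proof}
For $t\geq 1$ put $f_t=f_0-(\lambda-1)t^{-1}\tanh tr$. This function satisfies the hypotheses of Lemma~\ref{lem:near}. It is odd and $f_t'(0)=1$, while $h_0$ is even. So $g_{h_0,f_t}$ extends to a complete smooth metric on the simply connected manifold $X$, and its distance function $d_t$ is $\CAT{-1/2}$.

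Let $d_0$ be the distance function of $X_0$. Clearly $d_t\leq d_0$. Given $0<\epsilon<1$, for large $t$ we have $f_t\geq(1-\epsilon)f_0$ on $[\epsilon,\infty)$. Take any path, and consider its portion between its first and last points in $\{r\leq\epsilon\}$. Replacing this portion by two radial segments and its projection to $P$ shows that $d_0\leq(1-\epsilon)^{-1}d_t+2\epsilon$. Thus $d_t\to d_0$ pointwise. The four-point condition passes to the limit, and it characterizes $\CAT{-1/2}$ spaces among complete geodesic spaces \cite[Proposition~II.1.11]{BH99}.
\end{proof}

\subsection{Dividing by \texorpdfstring{$H$}{H}}
The \emph{vertical length} of a path in $X_0\smallsetminus P$ is the integral of the $g_\ver$-norm of the vertical part of its velocity.

\begin{lemma}\label{lem:winding}
A geodesic segment of $X_0$ that misses $P$ has vertical length at most $\pi/\lambda$.
\end{lemma}

\begin{proof}
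Write $f=f_0$, and let $\theta$ be the vertical length as a function of time. The fields $v_1,v_2,v_3$ are orthogonal Killing fields of length $f$ that span $\ver$. Their inner products with the velocity are constant, so $J=f^2\dot\theta$ is constant. We may assume that $J>0$. The Hessian of $r$ has the positive eigenvalues $a$ on $\hor$ and $b$ on $\ver$, so
\[
\ddot r\geq J^2f'/f^3>0 .
\]
Cut the segment at the point where $r$ takes its minimum $r_{\min}$, and parametrize each piece starting from that point. On each piece $\dot r\geq0$, so $\dot r^2+J^2f^{-2}$ is nondecreasing. With $p=f(r_{\min})$, it follows that $\dot r\geq J\sqrt{p^{-2}-f^{-2}}$. Since $f'\geq\lambda$, the vertical length of each piece is at most
\[
\int_{r_{\min}}^\infty\frac{dr}{f^2\sqrt{p^{-2}-f^{-2}}}
\leq\frac1\lambda\int_p^\infty\frac{df}{f^2\sqrt{p^{-2}-f^{-2}}}=\frac{\pi}{2\lambda}.\qedhere
\]
\end{proof}

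\begin{proposition}\label{prop:quotient}
The quotient metric space $X_0/H$ is locally $\CAT{-1/2}$.
\end{proposition}

\begin{proof}
By homogeneity there is $\ell>0$ such that the holonomy of $E$ around any loop in $P$ of length less than $\ell$ moves unit vectors by an angle less than $\pi/20$. We claim that every geodesic triangle in $X_0/H$ of perimeter less than $\ell$ lifts to a closed curve in $X_0$.

The quotient map is a Riemannian covering away from $P$, and each point of $P$ has a single preimage. If the triangle meets $P$, we lift each of its open arcs in the complement of $P$ arbitrarily, and we obtain a closed curve.

Suppose that it misses $P$. Lift it to a path from a point $x$ to a point $ux$, where $u\in H$. Any lift of a side is a geodesic, because its length equals the distance between the images of its endpoints. By Lemma~\ref{lem:winding}, the lifted path has vertical length at most $3\pi/20$. Its projection to $P$ is a loop of length less than $\ell$. So the normal directions of $x$ and $ux$ make an angle less than $3\pi/20+\pi/20=\pi/5$. This forces $u=1$, and the claim follows.

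In both cases the lift is a geodesic triangle with the same side lengths. It satisfies the $\CAT{-1/2}$ inequality by Lemma~\ref{lem:X0}. The quotient map is $1$-Lipschitz, so the original triangle satisfies it too. Hence small balls in $X_0/H$ are convex and $\CAT{-1/2}$.
\end{proof}

\subsection{Returning to the symmetric metric}
When $h$ and $f$ are large and $a$ and $b$ vary slowly, the curvature \eqref{eq:curvature} is close to
\[
R_{a,b,c}=\Delta_{a,b}+c(b-a)A_1+c^2A_2 ,
\]
where $\Delta_{a,b}$ has eigenvalues $-a^2,-ab,-b^2,-a^2,-b^2$ on the five subspaces in Lemma~\ref{lem:curvature}. Let $L\subset\rr^3$ be the union of the segment from $(\mu,\mu,0)$ to $(1,2,0)$ and the segment from $(1,2,0)$ to $(1,2,1)$.

\begin{lemma}\label{lem:limit}
If $(a,b,c)\in L$, then $R_{a,b,c}(\omega)\leq-|\omega|^2$ for every decomposable bivector $\omega$.
\end{lemma}

\begin{proof}
On the first segment $c=0$ and $a,b\geq1$, so the statement is clear. For the symmetric metric we have $(a,b,c)=(\tanh r,2\coth2r,\tanh r)$. Its curvature therefore tends to $R_{1,2,1}$ as $r\to\infty$, which proves the statement at $(1,2,1)$.

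Now let $0\leq c\leq1$. Every plane has an orthonormal basis $s\partial_r+w$, $v$ with $v,w\in TE$. By the properties of $A_1$ and $A_2$ in Lemma~\ref{lem:curvature},
\begin{align*}
R_{1,2,c}\big((s\partial_r+w)\wedge v\big)
&=R_{1,2,1}\big((s\partial_r+cw)\wedge v\big)+(1-c^2)\,\Delta_{1,2}(w\wedge v)\\
&\leq-(s^2+c^2|w|^2)-(1-c^2)|w|^2=-1 .\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:tube}
There are $r_1>0$, $D>0$ and a Riemannian metric on $X\smallsetminus P$, invariant under the stabilizer of $P$, with the following properties.
\begin{enumerate}
\item Its sectional curvature is at most $-1/2$.
\item It equals $g_{h_0,f_0}$ on $\{r\leq r_1\}$.
\item It equals the symmetric metric on $\{r\geq D\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $h''/h=a'+a^2$ and $f''/f=b'+b^2$. By Lemmas~\ref{lem:curvature} and~\ref{lem:limit}, there is $0<\delta<1$ such that $g_{h,f}$ has curvature at most $-1/2$ wherever
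\begin{equation}\label{eq:slow}
h,f>1/\delta,\qquad |a'|,|b'|<\delta,\qquad d\big((a,b,c),L\big)<\delta .
\end{equation}
We define $h$ and $f$ in four stages, using that $(\log c)'=b-2a$.

We start with $h=h_0$ and $f=f_0$, for which Lemma~\ref{lem:near} applies. As $r\to\infty$, these functions tend to infinity, $a'$ and $b'$ tend to $0$, and $(a,b,c)$ tends to $(\mu,\mu,0)$. We keep them until \eqref{eq:slow} holds with $\delta/4$ in place of $\delta$.

Next we prescribe $a$ and $b$, and recover $h$ and $f$ by integration. We move $(a,b)$ slowly to $(1,2)$, staying close to the segment from $(\mu,\mu)$ to $(1,2)$ and inside the half-plane $b\leq2a$. Then $h$ and $f$ increase and $c$ does not, so \eqref{eq:slow} persists.

In the third stage we take $a=1$ and $b=2+\phi$. Here $\phi\geq0$ is a compactly supported function with $\phi$ and $|\phi'|$ less than $\delta$, whose integral is chosen so that $c$ rises exactly to $1$. Again \eqref{eq:slow} holds. From then on $h=\frac12\exp(r+r_*)$ and $f=h^2$, for some constant $r_*$.

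Finally, $\log h$ and $\log f$ now differ from the logarithms of $\cosh(r+r_*)$ and $\sinh(r+r_*)\cosh(r+r_*)$ by functions that tend to $0$ with all their derivatives. Far enough out, we can pass from the former pair to the latter with a cutoff function while keeping \eqref{eq:slow}.

To finish, we reparametrize $r$ by a diffeomorphism of $[0,\infty)$ that is the identity near $0$ and is $r\mapsto r+r_*$ for large $r$.
\end{proof}

\section{The space \texorpdfstring{$Y$}{Y} and its boundary}\label{sec:boundary}

\begin{choice}\label{choice:q}
Fix $r_1$ and $D$ as in Proposition~\ref{prop:tube}, and let $q\geq3$ satisfy $q^2/2-1>\cosh2D$. We write $\Lambda=\Lambda_q$ and $\Gamma=\Gamma_q$. Let $\Lambda_P$ be the stabilizer of $P$ in $\Lambda$, let $K$ be the normal closure of $H$ in $\Gamma$, and let $Q=Q_q=\Gamma/K$.
\end{choice}

\subsection{The space \texorpdfstring{$Y$}{Y}}
We use the developability theorem of Gromov and Haefliger \cite[Theorem~III.$\mathcal G$.2.15]{BH99}. It says that a connected, Hausdorff, complete groupoid of local isometries of curvature at most $\kappa\leq0$ is equivalent to the action of its fundamental group on a complete $\CAT{\kappa}$ space. It applies in particular to a compact connected orbispace modelled on quotients of locally $\CAT{\kappa}$ spaces by finite groups of isometries.

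\begin{proposition}\label{prop:Y}
The group $Q$ acts geometrically on a proper $\CAT{-1}$ space $Y$. There are a closed subset $S\subset Y$ and a number $0<\epsilon<1$ such that the following hold.
\begin{enumerate}
\item\label{item:smooth} $Y\smallsetminus S$ is locally isometric to a Riemannian $n$-manifold.
\item\label{item:convex} $S$ has countably many components. Each is convex and is isometric to a rescaled copy of $P$.
\item\label{item:product} The open $\epsilon$-neighborhoods of the components are disjoint. The neighborhood of a component $P'$ is homeomorphic to the product of $P'$ and the open cone of radius $\epsilon$ on $\Sigma$. The first coordinate is the nearest point projection to $P'$, and the radial coordinate of the cone is the distance to $P'$.
\item\label{item:manifold} $Y$ is a topological $n$-manifold.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:lattice}, the $D$-neighborhoods of the distinct $\Gamma$-translates of $P$ are disjoint. Install the metric of Proposition~\ref{prop:tube} in each of them. This gives a $\Gamma$-invariant Riemannian metric of curvature at most $-1/2$ on $X^\circ=X\smallsetminus\Gamma P$.

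Let $T$ be the tube $\{r<r_1\}$ around $P$, with the local metric of $X_0$. Its stabilizer in $\Gamma$ is $\Lambda_P\times H$. This group acts freely on $T\smallsetminus P$, and $\Lambda_P$ acts freely on $T/H$. We give the compact space $X/\Gamma$ the structure of an orbispace by gluing two open pieces along the manifold $(T\smallsetminus P)/(\Lambda_P\times H)$. The first piece is the Riemannian orbifold $X^\circ/\Gamma$. The second is the space $(T/H)/\Lambda_P$, with trivial isotropy groups. In other words, we forget the isotropy along the image of $P$ and keep it everywhere else.

By Proposition~\ref{prop:quotient} this orbispace has curvature at most $-1/2$. The spaces $X^\circ$ and $T\smallsetminus P$ are simply connected because $P$ has codimension four, and $T/H$ is contractible. By van Kampen's theorem, the fundamental group of the orbispace is the pushout of
\[
\Gamma\longleftarrow\Lambda_P\times H\longrightarrow\Lambda_P ,
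\]
which is $Q$. The developability theorem gives a geometric action of $Q$ on a complete, locally compact $\CAT{-1/2}$ space $Y$. We rescale $Y$ to make it $\CAT{-1}$.

Let $S$ be the preimage of $P/\Lambda_P$ in $Y$. Then \eqref{item:smooth} holds by construction. Since $X_0/H\to P$ is a $1$-Lipschitz retraction, each component of $S$ is a cover of $P/\Lambda_P$ that is locally isometrically embedded in $Y$, up to the scale factor. By \cite[Proposition~II.4.14]{BH99} it is convex. It is therefore simply connected, which gives \eqref{item:convex}. It follows that each component of the preimage of $(T/H)/\Lambda_P$ is a copy of $T/H$. The principal bundle $E$ is trivial because $P$ is contractible, and \eqref{item:product} follows. Finally, \eqref{item:manifold} follows from \eqref{item:smooth}, \eqref{item:product} and Theorem~\ref{thm:recognition}\eqref{item:ds}.
\end{proof}

Let $Z=\partial Y$ be the Gromov boundary, and let $\Ybar=Y\cup Z$. Fix a basepoint $o\in Y\smallsetminus S$ and a metric $\bar d$ inducing the topology of $\Ybar$. The \emph{cone} over a subset of $\Ybar$ is the union of the geodesics from $o$ to its points, endpoints included. The cone over a nonempty compact set is compact and contractible.

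We recall some standard facts; see \cite{BH99,Bes96,Gui16}. The boundary of a hyperbolic group is finite-dimensional. The space $\Ybar$ is a compact absolute retract, and geodesic contraction towards $o$ pushes it instantly off $Z$. In particular $U\cap Y\to U$ is a homotopy equivalence for each open $U\subset\Ybar$. Finally, by hyperbolicity there is a nonincreasing function $\eta\colon\rr\to(0,\infty)$, tending to $0$ at $+\infty$, with the following property.
\begin{equation}\label{eq:visual}\tag{$\ast$}
\parbox{0.85\linewidth}{If a point or a geodesic ray lies at distance at least $t-1$ from $o$, then the closure in $\Ybar$ of its $2$-neighborhood has $\bar d$-diameter at most $\eta(t)$.}
\end{equation}

\subsection{The local cohomology of the boundary}
The next lemma is a version of \cite[Theorem~2.8]{Bes96}. We give a proof since $Q$ may have torsion.

\begin{lemma}\label{lem:cm}
The space $Z$ is a cohomology $(n-1)$-manifold with the \v Cech cohomology of $S^{n-1}$.
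\end{lemma}

\begin{proof}
Since $\Ybar$ is contractible, the reduced cohomology of $Z$ in degree $j$ is $H_c^{j+1}(Y)\cong H_{n-1-j}(Y)$. This gives the global statement.

Call a connected open set $U\subset\Ybar$ \emph{special} if its complement is nonempty and equal to its own cone. Each $\xi\in Z$ has a basis of special neighborhoods. Indeed, let $W$ be an open neighborhood of $\xi$ that misses $o$. The cone over $\Ybar\smallsetminus W$ is compact and misses $\xi$. The component of its complement that contains $\xi$ is special, because a geodesic moving away from $o$ cannot leave this component.

If $U$ is special, then $H_c^*(U)=\check H^*(\Ybar,\Ybar\smallsetminus U)=0$. The exact sequence of the pair $(U,U\cap Z)$ and Poincar\'e duality in $Y$ give isomorphisms
\[
H_c^j(U\cap Z)\cong H_c^{j+1}(U\cap Y)\cong H_{n-1-j}(U\cap Y)\cong H_{n-1-j}(U),
\]
which are natural for inclusions of special sets. So $H_c^{n-1}(U\cap Z)\cong\zz$, and inclusions of special sets induce isomorphisms in this degree. Since $\Ybar$ is locally contractible, each special neighborhood $U$ of $\xi$ contains another one $V$ such that $H_c^j(V\cap Z)\to H_c^j(U\cap Z)$ vanishes for all $j\neq n-1$. Together with finite dimensionality, these are the defining conditions for a cohomology manifold.
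\end{proof}

\subsection{Pushing discs to infinity}
Let $\mathcal C\subset Y$ be the cone over $S$, and let $\mathcal R=Y\smallsetminus\mathcal C$. Note that $\mathcal C$ contains $S$ and $o$.

For $y\in\mathcal R$, the segment $[o,y]$ extends to a unique geodesic ray. Indeed, it extends uniquely as a Riemannian geodesic for as long as the extension misses $S$. Local geodesics in $Y$ are geodesics, so if the extension reached $S$ then $y$ would lie in $\mathcal C$. Let $\rho(y)\in Z$ be the endpoint of this ray, and put $\rho(\xi)=\xi$ for $\xi\in Z$.

\begin{lemma}\label{lem:retraction}
The map $\rho\colon\mathcal R\cup Z\to Z$ is continuous, and $\bar d(y,\rho(y))\leq\eta(d(o,y))$ for all $y\in\mathcal R$.
\end{lemma}

\begin{proof}
The estimate follows from \eqref{eq:visual}, and it implies continuity at points of $Z$. Suppose that $y_i\to y\in\mathcal R$. If $\xi$ is an accumulation point of the sequence $\rho(y_i)$, then $y$ lies on the ray from $o$ to $\xi$, so $\xi=\rho(y)$.
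\end{proof}

By a \emph{$j$-set} we mean the image in $Y$ of a Lipschitz map defined on a compact subset of $\rr^j$. By convexity of the metric, the cone over a $j$-set is a $(j+1)$-set. So Proposition~\ref{prop:Y}\eqref{item:convex} shows that $\mathcal C$ is a countable union of $(n-3)$-sets.

\begin{lemma}\label{lem:avoid}
Let $U$ be a surface, let $A\subset U$ be compact, and let $C$ be a $j$-set with $j\leq n-3$. Every continuous map $U\to Y\smallsetminus S$ has arbitrarily small compactly supported perturbations under which the image of $A$ misses $C$.
\end{lemma}

\begin{proof}
The conclusion is an open condition, so we may treat finitely many small pieces of $A$ in turn. We may thus assume that a neighborhood of $A$ maps into one chart of $Y\smallsetminus S$, and that the map is smooth there. In this chart, the translations that make the image of $A$ meet $C$ form a locally Lipschitz image of a subset of $\rr^{j+2}$. This image has measure zero in $\rr^n$. We apply a small translation outside it, cut off away from $A$.
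\end{proof}

The lemma does not allow us to move a disc off $S$, because a loop that is essential in the link $\Sigma$ cannot be contracted nearby in $Y\smallsetminus S$. We will instead slide such loops along $S$ to infinity. Let $\mathbb D$ be the closed $2$-disc.

\begin{proposition}\label{prop:push}
Let $\varphi\colon\mathbb D\to\Ybar$ be a continuous map such that $U=\varphi^{-1}(Y)$ is either $\mathbb D$ or its interior.
\begin{enumerate}
\item\label{item:one} There is a continuous map $\psi\colon\mathbb D\to\mathcal R\cup Z$ that agrees with $\varphi$ outside $U$ and satisfies
\[
\bar d(\varphi(x),\psi(x))\leq\eta\big(d(o,\varphi(x))\big)\qquad\text{for all }x\in U .
\]
\item\label{item:two} Given two maps $\varphi_1,\varphi_2\colon\mathbb D\to Y$, the maps $\psi_1,\psi_2$ can be chosen so that $\rho\circ\psi_1$ and $\rho\circ\psi_2$ have disjoint images.
\end{enumerate}
\end{proposition}

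\begin{proof}
Let $\epsilon$ be as in Proposition~\ref{prop:Y}. Choose a locally finite triangulation of $U$ in which the image of each triangle has diameter less than $\epsilon/10$. The set $S$ is nowhere dense, and it does not locally separate $Y$ because $\Sigma$ is connected. So we can move $\varphi|_U$ by less than $\epsilon/10$ to a map $\varphi'$ that sends the $1$-skeleton into $Y\smallsetminus S$.

Let $\Theta$ be a triangle such that $\varphi'(\Theta)$ contains a point $p$ of a component $P'$ of $S$. Then $\varphi'(\Theta)$ lies within $\epsilon/2$ of $p$. The function $d(o,\cdot)$ is convex, so on every complete geodesic of $P'$ through $p$ it is nondecreasing along at least one of the two rays from $p$. Choose such a ray $\gamma$. There are infinitely many possibilities for its endpoint $\gamma(\infty)$.

In the coordinates of Proposition~\ref{prop:Y}\eqref{item:product}, write $\varphi'|_{\partial\Theta}=(\alpha,\beta)$. Here $\alpha$ is a loop in $P'$ within $\epsilon/2$ of $p$, and $\beta$ is a loop in the cone that misses the apex. Identify $\Theta$ minus its center with $\partial\Theta\times[0,\infty)$, and redefine the map on $\Theta$ as follows. Over $[0,1]$, contract $\alpha$ to $p$ along geodesics of $P'$ and keep $\beta$ fixed. At the parameter $1+s$, use the loop $(\gamma(s),\beta)$. Send the center to $\gamma(\infty)$. The new map is continuous on $\Theta$, and it takes the punctured triangle into the $\epsilon$-neighborhood of $\gamma$ in $Y\smallsetminus S$.

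Do this for every such triangle, and let $U'$ be $U$ minus their centers. We obtain a map $\varphi''\colon U'\to Y\smallsetminus S$. Put $w(x)=\min\{1,d(\varphi''(x),S)\}$. The continuous maps $U'\to Y$ at finite distance from $\varphi''$ in the metric
\[
(\psi,\psi')\longmapsto\sup_{x\in U'}d(\psi(x),\psi'(x))/w(x)
\]
form a complete metric space. Let $\mathcal B$ be the open unit ball around $\varphi''$. It is a Baire space, and its elements take values in $Y\smallsetminus S$. By Lemma~\ref{lem:avoid}, for each compact $A\subset U'$ and each $(n-3)$-set $C$, the condition $\psi(A)\cap C=\emptyset$ is open and dense in $\mathcal B$. Hence some $\psi\in\mathcal B$ takes values in $\mathcal R$.

Extend $\psi$ to the centers by the points $\gamma(\infty)$, and to $\mathbb D\smallsetminus U$ by $\varphi$. The extension is continuous at the centers, because $\psi$ is within distance $1$ of $\varphi''$. For $x\in U$, the points $\varphi(x)$ and $\psi(x)$ lie in the closure of the $2$-neighborhood of a single point or ray, whose distance from $o$ is at least $d(o,\varphi(x))-1$. So \eqref{eq:visual} gives the estimate in \eqref{item:one}. The estimate implies continuity along $\mathbb D\smallsetminus U$, and \eqref{item:one} is proved.

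In the situation of \eqref{item:two} there are finitely many centers, and we choose the rays $\gamma$ so that their endpoints are all distinct. We run the Baire argument on $U_1'\sqcup U_2'$, with two more countable families of conditions. First, $\psi$ must miss the rays from $o$ to the points $\gamma(\infty)$. These rays are countable unions of $1$-sets. Second, for $A_1$ and $A_2$ in compact exhaustions of $U_1'$ and $U_2'$, the set $\psi(A_2)$ must miss the cone over $\psi(A_1)$, and likewise with the indices exchanged. Each of the latter conditions is open. To see that it is dense, first make $\psi$ smooth near $A_1$. The cone over $\psi(A_1)$ is then a $3$-set, and Lemma~\ref{lem:avoid} applies on $U_2'$ because $3\leq n-3$.

With these conditions, no ray from $o$, taken together with its endpoint, meets both $\psi_1(\mathbb D)$ and $\psi_2(\mathbb D)$. This proves \eqref{item:two}.
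\end{proof}

\begin{corollary}\label{cor:discs}
Every loop in $Z$ bounds a disc in $Z$, small loops bound small discs, and $Z$ has the disjoint discs property.
\end{corollary}

\begin{proof}
Points of $Y$ that are $\bar d$-close to $Z$ are far from $o$. So by Lemma~\ref{lem:retraction} and Proposition~\ref{prop:push}\eqref{item:one}, the map $\rho\circ\psi$ is uniformly $\bar d$-close to $\varphi$ whenever the image of $\varphi$ is close to $Z$.

A loop in $Z$ bounds a disc $\varphi$ in the compact absolute retract $\Ybar$, and the disc can be taken small if the loop is small. Using the geodesic contraction, we push the interior of the disc slightly off $Z$. Then $\rho\circ\psi$ is a disc in $Z$ with the same boundary, and it is small if $\varphi$ is.

Given two discs in $Z$, push them slightly into $Y$ to get maps $\varphi_1$ and $\varphi_2$. Proposition~\ref{prop:push}\eqref{item:two} then provides disjoint approximations in $Z$.
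\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q$ range over the integers allowed in Choice of constants~\ref{choice:q}. Since $\Gamma=\Lambda H$ and $H\leq K$, the map $\Lambda\to Q$ is onto. The group $K$ contains two conjugates of $H$ with disjoint fixed sets in $X$, so it is infinite by Cartan's fixed point theorem. The kernel $\Lambda\cap K$ has finite index in $K$, so it is infinite too.

Lattices in $\Sp(m,1)$ have property (T), and this property passes to quotients \cite{BHV08}. So $Q$ has property (T). By Proposition~\ref{prop:Y} it is word hyperbolic, with boundary $Z$.

By Lemma~\ref{lem:cm}, Corollary~\ref{cor:discs} and Theorem~\ref{thm:recognition}\eqref{item:hur}, the space $Z$ is a connected ANR homology $(n-1)$-manifold. To compute its index, attach an external collar to form
\[
W=\Ybar\cup_Z\big(Z\times[0,1)\big).
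\]
This is a finite-dimensional ANR, since it is the union of two closed ANRs along an ANR. At a point $\xi\in Z$, the local homology of $\Ybar$ vanishes because $\Ybar\smallsetminus\{\xi\}$ is contractible. The local homology of the collar vanishes as well. The Mayer--Vietoris sequence gives
\[
H_j(W,W\smallsetminus\{\xi\})\cong H_{j-1}(Z,Z\smallsetminus\{\xi\}).
\]
So $W$ is a connected ANR homology $n$-manifold. It contains both the manifold $Y$ and the product $Z\times(0,1)$ as open subsets. By Theorem~\ref{thm:recognition}\eqref{item:quinn}, the index of $Z$ is $1$.

Since $n-1\geq7$ and $Z$ has the disjoint discs property, Theorem~\ref{thm:recognition}\eqref{item:edwards} shows that $Z$ is a closed manifold. It is simply connected and has the cohomology of $S^{n-1}$. By the generalized Poincar\'e conjecture \cite{New66} it is homeomorphic to $S^{n-1}$. This proves \eqref{item:sphere}.

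Both $Z$ and $\Ybar$ are ANRs, so every open neighborhood $U$ of $Z$ in $\Ybar$ contains a smaller one $V$ that deforms into $Z$ within $U$. Loops in $V\cap Y$ therefore contract in $U$, and hence in $U\cap Y$. Thus the contractible manifold $Y$ is one-ended and simply connected at infinity. A contractible open manifold of dimension at least $5$ with these properties is Euclidean \cite{Sie68}. This proves \eqref{item:cat}.

For \eqref{item:euler}, recall that the rational Euler characteristic of a group acting properly and cocompactly on a contractible complex is the sum of $(-1)^{\dim s}/|\operatorname{Stab}(s)|$ over the orbits of cells $s$. It depends only on the group, being equal to the $L^2$-Euler characteristic \cite[\S6.6]{Luc02}. A triangulation of the orbifold $X/\Gamma$ lifts to both $X$ and $Y$. The cells in $P/\Lambda_P$ have stabilizers of order $120$ in $\Gamma$ and of order $1$ in $Q$. All other cells have the same stabilizers in the two groups. Hence
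\[
\chi(Q)=\tfrac1{120}\,\chi(X/\Lambda)+\tfrac{119}{120}\,\chi(P/\Lambda_P).
\]
By Hirzebruch proportionality, each Euler characteristic on the right is a positive constant times the volume. The volume of $X/\Lambda_q$ tends to infinity with $q$, because any finite set of matrices over $\mathcal O$ injects modulo large $q$.
\end{proof}

The corollary rests on a standard consequence of the superrigidity theorems of Corlette and Gromov--Schoen \cite{Cor92,GS92}. A finite-dimensional representation of a cocompact lattice in $\Sp(m,1)$, over any field, has finite image or finite kernel; see the proof of \cite[Theorem~8.1]{Kap05}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A representation of $Q$ pulls back to a representation of $\Lambda$ with infinite kernel. This gives \eqref{item:linear}.

Suppose that $Q$ is quasi-isometric to a symmetric space. After discarding a compact factor, this space has rank one and dimension $n\geq8$. By the quasi-isometric rigidity theorems of Sullivan, Tukia, Pansu and Chow (see \cite{DK18}), the group $Q$ then acts geometrically on it. The isometry group of such a space is linear, which contradicts \eqref{item:linear}. Next, suppose that a finite-index subgroup $Q'$ of $Q$ embeds in a connected Lie group. By inducing representations we see that \eqref{item:linear} holds for $Q'$, so $Q'$ has finite image under the adjoint representation. Then $Q'$ is virtually abelian, which is absurd. This proves \eqref{item:qi}.

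A non-elementary hyperbolic group acts minimally on its boundary. So $\Lambda$ acts minimally on the sphere $Z$, and the infinite normal subgroup $N=\Lambda\cap K$ acts trivially. On the other hand, $N$ has full limit set in $\partial X$, so all its orbits in $\partial X$ are dense. The image of an equivariant map $Z\to\partial X$ would consist of fixed points of $N$, so there is no such map. A continuous equivariant map $\partial X\to Z$ would be constant on $N$-orbits, hence constant, and its value would be a fixed point of $\Lambda$ in $Z$. This contradicts minimality and proves \eqref{item:action}.
\end{proof}

\section{Questions}\label{sec:questions}

Any finite subgroup of $\Gamma_q$ that fixes a point outside the translates of $P$ survives in $Q_q$, and our argument gives no way to exclude such subgroups. A torsion-free subgroup of finite index in $Q_q$ would be the fundamental group of a closed, locally $\CAT{-1}$ manifold; compare Remark~\ref{rmk:torsion}.

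\begin{question}
Are the groups $Q_q$ virtually torsion-free?
\end{question}

The homeomorphism between $Z$ and the sphere comes from Edwards' theorem, so we have no control over the regularity of the action in Corollary~\ref{cor:main}\eqref{item:action}.

\begin{question}
Can a lattice in $\Sp(m,1)$, with $m\geq2$, act on $S^{4m-1}$ by bi-Lipschitz homeomorphisms of the round metric, with infinite kernel and infinite image?
\end{question}

Our construction needs a fixed set of codimension four, and the Cayley hyperbolic plane has no totally geodesic submanifold of that codimension.

\begin{question}
Does some cocompact lattice in $F_4^{-20}$ have a quotient by an infinite normal subgroup that is word hyperbolic with boundary $S^{15}$?
\end{question}

\begin{thebibliography}{BHC62}

\bibitem[And87]{And87} M.~T. Anderson, \emph{Metrics of negative curvature on vector bundles}, Proc. Amer. Math. Soc. \textbf{99} (1987).

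\bibitem[BLW10]{BLW10} A.~Bartels, W.~L\"uck and S.~Weinberger, \emph{On hyperbolic groups with spheres as boundary}, J. Differential Geom. \textbf{86} (2010).

\bibitem[BHV08]{BHV08} B.~Bekka, P.~de~la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[Bes87]{Bes87} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Bes96]{Bes96} M.~Bestvina, \emph{Local homology properties of boundaries of groups}, Michigan Math. J. \textbf{43} (1996).

\bibitem[Bor60]{Bor60} A.~Borel, \emph{Seminar on transformation groups}, Ann. of Math. Studies 46, Princeton University Press, 1960.

\bibitem[BHC62]{BHC62} A.~Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. \textbf{75} (1962).

\bibitem[BM22]{BM22} J.~Bowden and K.~Mann, \emph{$C^0$ stability of boundary actions and inequivalent Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

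\bibitem[Bre97]{Bre97} G.~E. Bredon, \emph{Sheaf theory}, second edition, Springer, 1997.

\bibitem[BH99]{BH99} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Can79]{Can79} J.~W. Cannon, \emph{Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. \textbf{110} (1979).

\bibitem[Cap18]{Cap18} P.-E. Caprace, \emph{A sixteen-relator presentation of an infinite hyperbolic Kazhdan group}, Enseign. Math. \textbf{64} (2018); arXiv:1708.09772.

\bibitem[Cor92]{Cor92} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992).

\bibitem[Dav86]{Dav86} R.~J. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem[DJ91]{DJ91} M.~W. Davis and T.~Januszkiewicz, \emph{Hyperbolization of polyhedra}, J. Differential Geom. \textbf{34} (1991).

\bibitem[DK18]{DK18} C.~Dru\c{t}u and M.~Kapovich, \emph{Geometric group theory}, Amer. Math. Soc., 2018.

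\bibitem[Fis11]{Fis11} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011.

\bibitem[FM10]{FM10} K.~Fujiwara and J.~F. Manning, \emph{CAT(0) and CAT($-1$) fillings of hyperbolic manifolds}, J. Differential Geom. \textbf{85} (2010).

\bibitem[Gro01]{Gro01} M.~Gromov, \emph{CAT($\kappa$)-spaces: construction and concentration}, Zap. Nauchn. Sem. POMI \textbf{280} (2001).

\bibitem[GS92]{GS92} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem[GT87]{GT87} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987).

\bibitem[Gui16]{Gui16} C.~R. Guilbault, \emph{Ends, shapes, and boundaries in manifold topology and geometric group theory}, in Topology and geometric group theory, Springer, 2016.

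\bibitem[Hur35]{Hur35} W.~Hurewicz, \emph{Homotopie, Homologie und lokaler Zusammenhang}, Fund. Math. \textbf{25} (1935).

\bibitem[Kap05]{Kap05} M.~Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. \textbf{9} (2005).

\bibitem[LR]{LR25} J.-F. Lafont and L.~Ruffoni, \emph{Relative cubulation of relative strict hyperbolization}, with an appendix by D.~Groves and J.~Manning, arXiv:2304.14946.

\bibitem[Lan19]{Lan19} C.~Lange, \emph{When is the underlying space of an orbifold a manifold?}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem[L\"uc02]{Luc02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[MR26]{MR26} J.~Manning and L.~Ruffoni, \emph{Incubulable hyperbolic $3$-pseudomanifold groups}, arXiv:2601.02655.

\bibitem[Min]{Min} B.~Minemyer, \emph{Complex hyperbolic Gromov--Thurston metrics and almost $1/4$-pinched K\"ahler manifolds}, preprint.

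\bibitem[MS80]{MS80} G.~D. Mostow and Y.-T. Siu, \emph{A compact K\"ahler surface of negative curvature not covered by the ball}, Ann. of Math. \textbf{112} (1980).

\bibitem[New50]{New50} M.~H.~A. Newman, \emph{Local connection in locally compact spaces}, Proc. Amer. Math. Soc. \textbf{1} (1950).

\bibitem[New66]{New66} M.~H.~A. Newman, \emph{The engulfing theorem for topological manifolds}, Ann. of Math. \textbf{84} (1966).

\bibitem[Qui87]{Qui87} F.~Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. \textbf{34} (1987).

\bibitem[Sie68]{Sie68} L.~C. Siebenmann, \emph{On detecting Euclidean space homotopically among topological manifolds}, Invent. Math. \textbf{6} (1968).

\end{thebibliography}

\end{document}
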